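# Continuity of all Lyapunov exponents for analytic and Gevrey cocycles over toral endomorphisms and Anosov maps.

Claude

*Autonomous unpublished manuscript*

## 1 Introduction.

This paper concerns the dependence of Lyapunov exponents on the cocycle when the base map has positive entropy. Let $T:\mathbb T^d\to\mathbb T^d$ preserve Lebesgue measure and be ergodic, and let $A:\mathbb T^d\to GL_m(\mathbb C)$ be continuous. Put

$$M_n(x)=A(T^{n-1}x)\cdots A(x),\qquad L_n=\frac1n\int\log\|M_n(x)\|\,dx. \tag{1.1}$$

The sequence $nL_n$ is subadditive, so $L(T,A)=\lim L_n=\inf L_n$ exists. The Lyapunov exponents $\lambda_1\ge\dots\ge\lambda_m$ are determined by $\lambda_1+\dots+\lambda_i=L(T,\wedge^iA)$.

The cocycle $A$ is Gevrey of index $s\ge1$ if

$$\|\hat A(\xi)\|\le Ce^{-c|\xi|^{1/s}},\qquad \xi\in\mathbb Z^d. \tag{1.2}$$

Index $1$ means real analytic. A sequence of such cocycles converges if it converges uniformly and satisfies (1.2) with fixed constants. A sequence of analytic maps $T$ converges if it does so uniformly on a fixed complex neighborhood of the torus.

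We prove the following.

**THEOREM 1** *Let $T$ be either*

*(a) an ergodic endomorphism of $\mathbb T^d$, or*

*(b) a real analytic volume preserving Anosov diffeomorphism of $\mathbb T^d$.*

*Let $m\ge1$ and $s\ge1$ be arbitrary. Then*

- *every exponent $\lambda_i(T,A)$ is continuous in $A$ on the Gevrey cocycles of index $s$;*
- *in case (b), every $\lambda_i(T,A)$ is jointly continuous in $(T,A)$.*

**Remarks.**

1. No bunching, holonomies, irreducibility or simplicity of the spectrum is assumed.
2. In (a), $T$ is any nonsingular integer matrix with no root of unity among its eigenvalues. It may be noninvertible, and it may have eigenvalues on the unit circle.
3. The proof applies to any family of maps with properties (H1)–(H3) of Section 2 and uniform constants.

For irrational rotations of the circle and analytic Schrödinger cocycles, continuity is the theorem of Bourgain and Jitomirskaya [8]. It followed the Diophantine results of Goldstein and Schlag [19], and was extended to several frequencies in [7] and to arbitrary matrices in [3] (see also [15]). Over rotations it fails for smooth cocycles [26] and for Gevrey index above two [18, 27].

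For independent random matrices, continuity under an irreducibility assumption is due to Furstenberg and Kifer [17]. That assumption was removed by Bocker and Viana [6] for $m=2$, and by Avila, Eskin and Viana [2] for all $m$.

For cocycles over hyperbolic maps that are not locally constant, the closest published results use invariant holonomies. Backes, Brown and Butler [4] treat $m=2$, and Duarte, Klein and Poletti [16] treat typical fiber-bunched cocycles. Holonomies are obtained from fiber bunching, a smallness condition on $\|M_n\|\,\|M_n^{-1}\|$. The role of that condition is singled out in [2] as an outstanding question. Theorem 1 shows that in the analytic and Gevrey classes it can be dropped, in every dimension.

**COROLLARY 2** *Each Lyapunov exponent of an analytic volume preserving Anosov diffeomorphism of $\mathbb T^d$ depends continuously on the diffeomorphism.*

**Proof.** Apply the second assertion of Theorem 1 to $A=DT$. ∎

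The sum of the positive exponents is continuous by domination; see [11] for continuity of this sum beyond uniform hyperbolicity. Corollary 2 also covers the individual exponents inside a bundle that has no dominated splitting.

**COROLLARY 3** *Let $T$ be as in Theorem 1 and let $v$ be a Gevrey function with values in the Hermitian $W\times W$ matrices. Each Lyapunov exponent of*

$$\Psi(n+1)+\Psi(n-1)+v(T^nx)\Psi(n)=E\Psi(n)$$

*is jointly continuous in $(E,v)$, with no restriction on the coupling.*

**Proof.** The transfer matrix is a Gevrey cocycle in $GL_{2W}(\mathbb C)$ that depends continuously on $(E,v)$. ∎

Scalar operators of this type were studied in [9, 1].

Some regularity is necessary: there are continuous counterexamples [5] and, over shifts, Hölder ones [6, 12]. Positive entropy alone is not enough, since the product of an Anosov map with a rotation inherits the examples of [18]. We do not decide whether Theorem 1 holds for all $C^\infty$ cocycles.

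As in [8], the proof bounds the decrease of $L_n$ by an induction on scales. Section 2 gives large deviation estimates on unstable leaves. Section 3 selects a holomorphic field of slowly growing subspaces, of maximal rank, on a single leaf. Section 4 is the main step. There a determinant count replaces that field by one that is piecewise polynomial on the torus and invariant up to an exponentially small error. In Section 5 we show that a typical vector stays away from this field, and deduce Theorem 1.

Several ingredients have earlier sources. The slow field is a finite-scale form of the invariant subspace of [17], called the equator in [2]. Plaques and coupling are used as in [14], and martingales as in [9]. Section 4 is a quantitative relative of the theorems on separately meromorphic functions [21] and of Journé's lemma [22], and its dimension count is of Thue–Siegel type. Estimate (5.4) takes the place of the avalanche principle of [19].

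The letters $c,C$ denote positive constants that may change from line to line. They depend only on $m$, on the gap $g$ introduced below, and on the constants in (H1)–(H3) and (2.2).

## 2 Large deviations.

We use the following properties of $T$. It is a volume preserving local diffeomorphism, and it is holomorphic with $\|(DT)^{\pm1}\|\le C$ on a complex $\rho_*$-neighborhood of the torus. It has two invariant, uniformly transverse foliations $W^u$ and $W^{cs}$, of dimensions $a\ge1$ and $b=d-a\ge0$. Inverse iterates are taken in the universal cover.

**(H1)** The tangent spaces of the leaves are $\alpha$-Hölder, for some $0<\alpha\le 1$. Near each $x$, each leaf is the real part of a uniformly bounded holomorphic graph over the complex $\rho_*$-ball in its tangent space. Write $W^u_\rho(x)$ and $W^{cs}_\rho(x)$ for the complex graphs over the $\rho$-balls. For $j\ge1$, as long as the radii are below $\rho_*$,

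$$T^{-j}W^u_\rho(T^jx)\subset W^u_{Ce^{-cj}\rho}(x),\qquad T^jW^{cs}_\rho(x)\subset W^{cs}_{Cj^C\rho}(T^jx). \tag{2.1}$$

**(H2)** In a ball of radius $\rho$ about a point $o$, use affine coordinates along the two tangent spaces at $o$. Label each leaf by its intersection with the complementary leaf through $o$. The map sending a point to its two labels is absolutely continuous with Jacobian $1+O(\rho^\alpha)$. The same holds for its restriction to each leaf.

**(H3)** For Lipschitz functions,
$$\Big|\int f_1\cdot f_2\circ T^j-\int f_1\int f_2\Big|\le Ce^{-cj}\|f_1\|_{\rm Lip}\|f_2\|_{\rm Lip}.$$

In case (a), the leaves are the translates of the expanding subspace $E^u$ and of its invariant complement. Then (H1) and (H2) are clear. A nonzero $\xi\in\mathbb Z^d$ cannot vanish on $E^u$. Otherwise the transpose $T'$ would have an invariant rational subspace with all eigenvalues in the closed unit disc, and these would be roots of unity by Kronecker's theorem. Since $E^u$ has a basis with algebraic entries, Liouville's inequality gives $|T'^j\xi|\ge ce^{cj}|\xi|^{-C}$ (compare [23]). Truncating both Fourier series at $e^{c'j}$ yields (H3).

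In case (b) these properties are classical. (H1) is the stable manifold theorem, with the graph transform applied to holomorphic graphs [13]. (H2) is absolute continuity with Hölder Jacobians [24, Ch. III]. (H3) is in [10]. The constants are uniform near a given $T$; for (H3) this is the stability of the spectral gap [20].

About $A$ we use only the following. There are $s,B$ such that for every $\tau\ge B$ there is a holomorphic $A^{[\tau]}$ with

$$\|(A^{[\tau]})^{\pm1}\|\le B\ \text{ on } |\operatorname{Im}x|<\tau^{-s},\qquad \sup_{\mathbb T^d}\|A-A^{[\tau]}\|\le e^{-\tau}. \tag{2.2}$$

A convergent Gevrey sequence satisfies (2.2) uniformly: increase $s$ and truncate the Fourier series at $|\xi|\le\tau^s$. The same applies to its exterior powers.

From here until Proposition 12 we carry out one step of the induction. Let $m\ge2$ and $g>0$. Choose $\epsilon>0$ small and an integer $Q$ large, and set

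$$\delta=\epsilon^2,\qquad R=Q^{m+1}+3,\qquad \eta=\delta^2/(10R).$$

Let $n$ be a sufficiently large perfect square. Write $\lambda=L_n$, and let $\Lambda_n$ be the quantity (1.1) for $\wedge^2A$. We assume

$$\Lambda_n\le2\lambda-g,\qquad L_j\ge\lambda-\eta\quad\text{for all } j\le n^R. \tag{2.3}$$

Put

$$N=n^{R^2+1},\qquad j_0=n^{1/2},\qquad \rho_0=e^{-n^{1/3}},\qquad \rho_1=e^{-n^{1/4}}.$$

A quantity is *negligible* if it is $O(\rho_1^c)$, with constants independent of $n$. Square roots, and sums of polynomially many negligible quantities, are negligible. We write $\theta\approx\theta'$ for measures at negligible total variation distance.

Replace $A$ by $A^{[N^2]}$. This changes products of length $O(N)$ by less than $e^{-N^2/2}$, an error absorbed in all estimates below.

Let $\nu_{p,\rho}$ be normalized volume on the ball of radius $\rho$ about $p$ in the real unstable leaf. Put $\nu_p=\nu_{p,\rho_0}$ and $\mathbb D_p=W^u_{100\rho_0}(p)$. Let $I_p$ be the real part of $W^u_{3\rho_0}(p)$.

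**LEMMA 4** *(i) Let $\theta$ be Lebesgue measure, or $\nu_{p,\rho}$ with $1/N\le\rho\le\rho_*$, or $T^{j_0}_*\nu_p$. Then $\theta\approx\int\nu_y\,d\theta(y)$. In the last case, for $\rho\le1/n$, also $\int\nu_{y,\rho}\,d\theta(y)\le2\theta$ up to a measure of negligible mass.*

*(ii) A point with law $T^{j_0}_*\nu_p$ can be coupled with a Lebesgue distributed point $y$ so that it lies in $W^{cs}_{C\rho_1}(y)$, outside a negligible event.*

**Proof.** (i) Leaf balls of radius $\rho$ have equal volumes up to a factor $1+O(\rho)$. Also, $y'$ lies in the ball about $y$ exactly when $y$ lies in the ball about $y'$. Hence averaging over such balls multiplies a leafwise density by $1+O(\rho^\alpha)$ wherever that density is constant, up to such a factor, at scale $2\rho$.

For Lebesgue measure this holds everywhere, by (H2). For the other two measures it holds away from the boundary of the support. For $T^{j_0}_*\nu_p$ this is the usual distortion bound, which follows from (2.1). The boundary layers have mass $O(N\rho_0)$ and $O(e^{-cj_0}/\rho_0)$, respectively.

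(ii) Put $\theta=T_*^{j_0}\nu_p$. Let $U$ be the affine product of the $\rho_0$-balls in the two tangent spaces at $p$. By (H2), a uniform point of $U$ can be coupled with a $\nu_p$-distributed point on the same local $cs$-leaf, except with probability $O(\rho_0^\alpha)$. After $j_0$ steps the two points are $Cj_0^C\rho_0$-close. Smoothing the indicator of $U$ and applying (H3) gives

$$\Big|\int f\,d\theta-\int f\,dx\Big|\le\rho_0^c\|f\|_{\rm Lip}.$$

Cut the torus into cubes of side about $\rho_1^{1-\alpha/4}$. Subdivide each, up to a negligible proportion, into cells that are products of $\rho_1$-cubes in the labels of (H2). Each cell lies between two affine boxes with volume ratio $1+O(\rho_1^c)$. Its $\theta$-measure therefore equals its volume up to such a factor.

Apart from the boundary layer, $\theta$ consists in each cell of complete unstable slices with almost constant density. By (H2), the cell and the $cs$-label have almost the same joint law under $\theta$ as under Lebesgue measure. This gives the coupling. ∎

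We next define a Markov chain, indexed by the multiples of $j_0$. Start at $p_0=p$. Given $p_j$, choose $q_j$ with law $\nu_{p_j}$ and set $p_{j+j_0}=T^{j_0}q_j$. Stop at $J=10N$ and put $x=T^{-J}q_J$. Let $\mathcal F_j$ be generated by $p_0,\dots,p_j$.

By (2.1), $T^jx\in I_{p_j}$. By Lemma 4(i) and downward induction,

$$\text{the law of } T^jx \text{ given } \mathcal F_j \text{ is }\approx\nu_{p_j}. \tag{2.4}$$

We will restart the chain at times up to $N$; the shorter horizon makes no difference.

**LEMMA 5** *Let $f\not\equiv0$ be holomorphic and vector valued on the ball of radius $100$ in $\mathbb C^{d'}$, $d'\le d$. Let $I$ be the real ball of radius $3$. Suppose $\sup|f|\le e^H\sup_I|f|$ with $H\ge1$, and let $0<\theta<1/2$. Then*

$$\operatorname{mes}\{y\in I:\ |f(y)|<\theta^{CH}\sup|f|\}\le C\theta. \tag{2.5}$$

*Moreover, for $y\in I$ outside a set of measure $CH^{d+2}\theta^{1/2}$,*

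$$|f(z)-f(y)|\le\tfrac12|f(y)|\quad\text{for all complex } z \text{ with } |z-y|\le\theta. \tag{2.6}$$

**Proof.** Inequality (2.5) is Cartan's estimate, applied on the real lines through a point where $\sup_I|f|$ is attained.

In view of (2.5), it suffices to prove (2.6), with $1/10$ in place of $1/2$, for each component $P$ of the Taylor polynomial of degree $D=CH\log(1/\theta)$. Discard the points $y$ that lie, along some coordinate line, within $C'D\theta$ of an isolated zero of some derivative $\partial^\beta P$. These points have measure at most $CD^{d+2}\theta$.

At the other points, $|\partial_i\partial^\beta P|\le(C'\theta)^{-1}|\partial^\beta P|$ for all $i,\beta$. Taylor's formula gives the claim if $C'$ is large. ∎

A *field of rank $r$ at $p$* is a holomorphic map $X:\mathbb D_p\to\wedge^r\mathbb C^m$ with decomposable values. Where $X(y)\ne0$, it defines an $r$-dimensional subspace $V(y)$. The field is

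- *tame* if $0<\sup_{\mathbb D_p}|X|\le e^{N^2}\sup_{I_p}|X|$;
- *regular* if $0<\sup_{\mathbb D_p}|X|\le e^n\inf_{\mathbb D_p}|X|$.

Along the chain, $X$ gives fields $X_j=(\wedge^rM_j\cdot X)\circ T^{-j}$ at $p_j$, with subspaces $V_j$.

**LEMMA 6** *Let $p$ be arbitrary and let $X$ be a tame field at $p$.*

*(i) Outside a negligible event, all $X_j$ with $0<j\le J$ are regular.*

*(ii) For $j\le N$, $\int\log\|M_j\|\,d\nu_p=jL_j+O(j_0)$. The same holds for $\wedge^2A$.*

*(iii) Let $n\mid\ell$, $q\ge n$ and $q\ell\le N$. Let $f(y,V)$ be the logarithm of $\|M_\ell(y)|_V\|$, of the volume expansion of $M_\ell(y)$ on $V$, or of $\|\wedge^2M_\ell(y)\|$. Put*

$$f_j=f(T^jx,V_j(T^jx)),\qquad \bar f_j=\int f(y,V_j(y))\,d\nu_{p_j}(y).$$

*Outside a negligible event,*

$$\Big|\sum_{0\le i<q}(f_{i\ell}-\bar f_{i\ell})\Big|\le n^{-1/4}q\ell. \tag{2.7}$$

**Proof.** (i) Apply (2.6) with $H=N^2$ and $\theta=Ce^{-cj_0}$. Outside a negligible event, $|X|$ varies by at most a factor $3$ on $T^{-j_0}\mathbb D_{p_{j_0}}$. Then $|X_{j_0}|$ varies by at most $3e^{Cj_0}\le e^n$. Regular fields are tame, so the argument repeats.

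(ii) On $cs$-leaves of radius $N^{-C}$, the matrix $M_j$ is holomorphic and $|\log\|M_j\||\le CN$. By (2.6) and (H2), for $y$ outside a negligible set, $\|M_j\|$ varies by at most a factor $3$ on $W^{cs}_{C\rho_1}(y)$. Since $\log\|M_j\|=\log\|M_j\circ T^{j_0}\|+O(j_0)$, the claim follows from Lemma 4(ii).

(iii) The function $f$ is $O(\ell)$ and is $e^{C\ell}$-Lipschitz in $(y,V)$. If $X_j$ is regular, then $V_j$ is $e^{2n}$-Lipschitz on $I_{p_j}$. In that case, replacing $T^jx$ by $T^{-C\ell}p_{j+C\ell}$ changes $f_j$ by at most $1$, for a large integer $C$.

The modified variable is $\mathcal F_{j+C\ell}$-measurable. By (2.4), its conditional mean given $\mathcal F_j$ is $\bar f_j+O(1)$. When $X_j$ is not regular, set it equal to $\bar f_j$. Azuma's inequality, applied to each residue class of $i$ modulo $C$, bounds the failure probability by $C\exp(-cqn^{-1/2})$. Now use (i). ∎

Apply (iii) with $V=\mathbb C^m$ and blocks of length $n$. For $\ell=n^i$ with $n^2\le\ell\le N$, outside a set of negligible $\nu_p$-measure,

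$$\log\|M_\ell\|\le(\lambda+Cn^{-1/4})\ell,\qquad \log\|\wedge^2M_\ell\|\le(2\lambda-g+Cn^{-1/4})\ell. \tag{2.8}$$

## 3 Slow subspaces.

We first fix one long product against which growth will be measured.

**LEMMA 7** *There is $K\in(n^{R-1},2n^{R-1}]$ with the following property. Put $S=M_K/\|M_K\|$. For every $p$ and every $\ell=n^i$ with $2\le i\le R-2$, the points $y$ satisfying*

$$\big|\log\|M_\ell(y)\|-\lambda\ell\big|\le\delta\ell, \tag{3.1}$$

$$\|M_K(y)\|\ge e^{(\lambda-2\delta)\ell}\|M_{K-\ell}(T^\ell y)\|, \tag{3.2}$$

$$\Big||S(y)v|-\frac{|M_\ell(y)v|}{\|M_\ell(y)\|}\Big|\le e^{-g\ell/2}\quad\text{for all unit vectors } v \tag{3.3}$$

*have $\nu_p$-measure at least $1-\delta$.*

Such points will be called *$\ell$-good*.

**Proof.** Write $\mathcal L_j=jL_j$ and $K_0=n^{R-1}$. Telescoping and (2.3) show that the average of $\mathcal L_K-\mathcal L_{K-\ell}$ over $K_0<K\le2K_0$ is at least

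$$\frac\ell{K_0}(\mathcal L_{2K_0}-\mathcal L_{K_0}-C\ell)\ge(\lambda-3\eta)\ell.$$

The numbers $\mathcal L_\ell+\mathcal L_{K-\ell}-\mathcal L_K$ are nonnegative, and $\mathcal L_\ell\le\lambda\ell$. So one $K$ makes them at most $3R\eta\ell$ for all the scales $\ell$ in question.

Put $P=M_\ell(y)$, $P'=M_{K-\ell}(T^\ell y)$ and

$$\chi(y)=\log\big(\|P'\|\,\|P\|/\|P'P\|\big)\ge0.$$

By (2.4) and Lemma 6(ii), $\int\chi\,d\nu_p\le4R\eta\ell$. Hence $\chi\le\delta\ell$ outside a set of measure $2\delta/5$.

By Lemma 6(ii), (2.3), (2.8) and Markov's inequality, (3.1) and (2.8) hold outside a set of measure $\delta/2$. At the remaining points (3.2) holds. There the first two singular values of $P$ satisfy $s_2/s_1\le e^{(-g+3\delta)\ell}$.

Write $P=s_1u\otimes w+P''$, with unit $u,w$ and $\|P''\|=s_2$. Then $\|P'P''\|\le e^\chi(s_2/s_1)\|P'P\|$. Thus $|P'Pv|/\|P'P\|$ and $|Pv|/\|P\|$ are both within $2e^\chi s_2/s_1$ of $|w(v)|$. This gives (3.3). ∎

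Define the *depth* of a subspace $V$ at $y$ by

$$D(y,V)=-\log\|S(y)|_V\|.$$

The identity $M_K(Ty)A(y)=A(T^Ky)M_K(y)$ gives

$$|D(Ty,A(y)V)-D(y,V)|\le C. \tag{3.4}$$

Let $r(t)$ be the largest rank of a tame field, at any point $p$, whose depth is at least $t$ on a set of $\nu_p$-measure at least $\epsilon$. Rank zero is allowed. The function $r(t)$ is nonincreasing, with values in $\{0,\dots,m-1\}$.

Hence $r(t)=r(t^Q)$ for some $t=n^{Q^i}$ with $1\le i\le m$. Fix this $t$ and put $r=r(t)$. We have two facts:

$$\nu_p\{D(y,V(y))\ge t\}<\epsilon\quad\text{for every tame field of rank } r+1, \tag{3.5}$$

$$\nu_p\{D(y,V(y))\ge t^Q\}\ge\epsilon\quad\text{for some tame field of rank } r. \tag{3.6}$$

The remaining scales are

$$\ell=t^2,\qquad k=t^3,\qquad h=t^{8d},\qquad \rho=h^{-C_1}.$$

Here $C_1$ is a large constant, and $Q$ is large compared with $C_1$.

Let $\tilde A=A^{[h^3]}$, let $\tilde M_j$ be its products, and put $\tilde M=\tilde M_{h^2}$. On the torus, $\|\tilde M_j-M_j\|\le e^{-h^3/2}$ for $j\le h^2$. By (2.1), $\tilde M$ is holomorphic on $cs$-leaves of radius $h^{-C}$, with $C$ independent of $C_1$.

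The next lemma spreads the field in (3.6) over the torus. In it, $C_2$ is any fixed constant.

**LEMMA 8** *Suppose $r\ge1$. Every point of the torus is within $\rho^2$ of a point $y_1$ with the following property. There is a holomorphic map $Y:W^u_{C_2\rho}(y_1)\to\wedge^r\mathbb C^m$ with decomposable values and $e^{-2n}\le|Y|\le1$, whose subspaces satisfy*

$$\|\tilde M(y)|_{V(y)}\|\le e^{(\lambda-3\delta)h^2} \tag{3.7}$$

*outside a set of $\nu_{y_1,C_2\rho}$-measure $\rho$.*

**Proof.** *Step 1: one field that is slow with high probability.* Run the chain with the field in (3.6). Let $\mathcal D$ be the event $D(x,V(x))\ge t^Q$. Let $\sigma$ be the first time $j$ at which $\mathbb P(\mathcal D\mid\mathcal F_j)<\epsilon/3$. Then $\mathbb P(\mathcal D,\sigma\le J)\le\epsilon/3$, so $\mathbb P(\sigma>J)\ge\epsilon/2$.

Suppose $j<\sigma$ and $j\le t^{Q-1}$. By (2.4) and (3.4), $V_j$ has depth at least $t^Q/2$ on a set of $\ell$-good points of $\nu_{p_j}$-measure at least $\epsilon/4$. On that set, (3.3) gives $\|M_\ell|_{V_j}\|\le2e^{-g\ell/2}\|M_\ell\|$. Therefore

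$$\int\log\|M_\ell|_{V_j}\|\,d\nu_{p_j}\le(\lambda-\epsilon g/9)\ell\le(\lambda-5\delta)\ell. \tag{3.8}$$

Among the positive multiples $j$ of $h^2$ below $t^{Q-1}$, there is one with

$$\mathbb P(j<\sigma\le j+h^2)\le2h^2t^{1-Q}.$$

The event that $\sigma>j$ and $X_j$ is regular belongs to $\mathcal F_j$ and has probability at least $\epsilon/3$. If in addition $\sigma>j+h^2$, then (3.8) and (2.7) give

$$\|M_{h^2}(T^jx)|_{V_j}\|\le e^{(\lambda-4\delta)h^2}$$

outside a negligible event.

Fix a suitable history up to time $j$. We obtain a point, again called $p$, and a regular field $X$ at $p$ such that

$$\nu_p\{\|M_{h^2}|_V\|>e^{(\lambda-4\delta)h^2}\}\le7\epsilon^{-1}h^2t^{1-Q}\le\rho^{2d+2}. \tag{3.9}$$

*Step 2: spreading.* Put $\theta=T_*^{j_0}\nu_p$. Let $\mathcal Z$ consist of the $T^{j_0}$-image of the set in (3.9), together with the part of the image leaf outside the support of $\theta$. By Lemma 4(i),

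$$\int\nu_{y,C_2\rho}(\mathcal Z)\,d\theta(y)\le3\rho^{2d+2}.$$

By Lemma 4(ii), each ball of radius $\rho^2$ has $\theta$-measure at least $c\rho^{2d}$. So each such ball contains a point $y_1$ of the support with $\nu_{y_1,C_2\rho}(\mathcal Z)\le\rho$.

On $W^u_{C_2\rho}(y_1)$, let $Y$ be a constant multiple of $(\wedge^r\tilde M_{j_0}\cdot X)\circ T^{-j_0}$. Its modulus varies by at most $e^{n+Cj_0}$. Shifting the product by $j_0$ steps and passing from $A$ to $\tilde A$ costs at most a factor $e^{Cj_0}$. Hence (3.7) holds outside $\mathcal Z$. ∎

## 4 Applications of interpolation.

Throughout this section $r\ge1$. The fields of Lemma 8 are holomorphic along unstable leaves, and $\tilde M$ is holomorphic along $cs$-leaves. We combine these facts to construct slow vectors that are polynomial in all variables.

Call $y$ *typical* if it is $h^2$-good and $\|\tilde M\|\le e^n\|M_{h^2}(y)\|$ on $W^{cs}_{C_2\rho}(y)$. For every $p$,

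$$\nu_p\{\text{typical points}\}\ge1-2\delta. \tag{4.1}$$

Indeed, by (2.6) and (H2), for $y$ outside a set of Lebesgue measure $1/h$, the norm $\|\tilde M\|$ varies by at most a factor $3$ on $W^{cs}_{h\rho}(y)$. This uses that $C_1$ is large. Shifting by $j_0$ steps changes norms by at most $e^{Cj_0}$. So Lemma 4(ii), (2.1) and Lemma 7 give (4.1).

A *horizontal ball* is a ball of radius at least $1/N$ in a real unstable leaf. By Lemma 4(i), (4.1) holds on horizontal balls up to a negligible error. In the same way, (3.5) gives the following.

> $(*)$ Let $X'$ have decomposable values in $\wedge^{r+1}\mathbb C^m$. Suppose it is holomorphic and bounded by $e^{Ch}$ on $\mathbb D_p$ for each $p$ in a horizontal ball. Suppose $|X'|\ge e^{-h}$ outside a negligible part of the ball. Then its depth is less than $t$ on a proportion at least $1-2\epsilon$ of the ball.

For a multi-index $\beta$, let $|\beta|=\max\beta_i$, and let $\psi_\beta$ be the corresponding product of Chebyshev polynomials. Let $\mathcal E$ be the filled ellipse with foci $\pm1$ and semiaxes $\cosh1$, $\sinh1$. The *cross* is the set of points with one coordinate in $\mathcal E$ and the others in $[-1,1]$.

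**LEMMA 9** *Let $1\le l\le h$ and $d'\le d$. Let $G$ be holomorphic on the polydisc of radius $3$ in $\mathbb C^{d'}$, with $|G|\le1$ on the cross. Suppose that each of the $l^{d'}$ nodes of the Chebyshev grid is within $h^{-3}$ of a real point where $|G|\le\theta$. Then*

$$|G|\le h^C(\theta+e^{-l})$$

*within distance $h^{-3}$ of $[-1,1]^{d'}$.*

**Proof.** The Chebyshev coefficients satisfy $|G_\beta|\le2^de^{-|\beta|}$, as one sees by using a variable in which $\beta_i$ is largest. Within $h^{-3}$ of the cube, $|\psi_\beta|\le\exp(C|\beta|h^{-3/2})$. So the terms with $|\beta|\ge l$ contribute at most $Ch^de^{-l}$.

The other terms form a polynomial. Its supremum on the cube is at most $C(\log h)^d$ times its maximum on the grid. By Markov's inequality for derivatives, moving a point by $h^{-3}$ changes its value by at most $C/h$ times that supremum. The claim follows. ∎

Fix a point $o$. Use the affine coordinates $y=(y',y'')\in\mathbb R^a\times\mathbb R^b$ of (H2), in units of $\rho$, and put $\square=[-1,1]^d$.

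The leaves meeting $\square$ are holomorphic graphs of slope at most $h^{-10}$ over polydiscs of radius $4$. We take $C_2$ so large that each such graph lies in the local leaf of radius $C_2\rho/2$ about any of its real points. Let $\Gamma_\omega$ be the $cs$-leaf whose label has $y'$-coordinate $\omega$.

By Lemma 8, choose a family $\mathcal H$ of at most $Ch^{4d}$ unstable leaves, each carrying a field $Y$. We require that their heights at $y'=0$ be $h^{-4}$-dense in $[-1,1]^b$ and stay $h^{-5}$ away from its boundary. If $b=0$, the family is a single leaf.

Let $\Omega$ be the set of $\omega\in[-1,1]^a$ such that (3.7) holds at the intersection of $\Gamma_\omega$ with every leaf of $\mathcal H$. By (H2),

$$\operatorname{mes}([-1,1]^a\setminus\Omega)\le Ch^{4d}\rho\le h^{-10d}. \tag{4.17}$$

A point is *clean for $o$* if it is typical, has $y''\in[-1,1]^b$, and lies on some $\Gamma_\omega$ with $\omega\in\Omega$.

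**LEMMA 10** *There are $\mathbb C^m$-valued polynomials $\Phi_1,\dots,\Phi_r$, of degree less than $h$ in each variable, such that*

*(i) $|\Phi_i|\le e^{\sqrt h}$ on $\square$;*

*(ii) $|S\Phi_i|\le e^{2\sqrt h-h}$ at clean points;*

*(iii) $\Xi=\Phi_1\wedge\dots\wedge\Phi_r$ satisfies $|\Xi|\ge e^{-h/20}$ outside a negligible subset of $\square$.*

**Proof.** Let $\mathcal P_l$ be the span of the $\psi_\beta$ with $|\beta|<l$, and let $\mathcal P=\mathcal P_h$. Use the Hilbert norm

$$\Big\|\sum F_\beta\psi_\beta\Big\|^2=\sum e^{2|\beta|}|F_\beta|^2.$$

Within $h^{-3}$ of the cross, $|F|\le Ch^d\|F\|$.

Let $\mathcal N(\omega)$ be the larger of $e^{(\lambda-\delta)h^2}$ and the supremum of $\|\tilde M\|$ over the complex points of $\Gamma_\omega$ with $|y''|_\infty\le3$. On $\mathcal P\otimes\mathbb C^m$ define the seminorm

$$[F]=\sup\Big\{\frac{|\tilde M(y)F(y)|}{\mathcal N(\omega)}:\ \omega\in\Omega,\ y\in\Gamma_\omega,\ y''\in[-1,1]^b\Big\}.$$

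At a clean point, $\mathcal N(\omega)\le e^n\|M_{h^2}(y)\|$. So (3.3) gives

$$|S(y)F(y)|\le e^n[F]+2e^{-gh^2/2}|F(y)|. \tag{4.2}$$

*Step 1: an upper bound.* We claim that for each $0\le l\le h$ there is a subspace of codimension at most $(m-r)l^d$ on which

$$[F]\le e^{4n-l}\|F\|. \tag{4.3}$$

This is clear for $l=0$. For $l\ge1$, take $l^b$ leaves of $\mathcal H$ with heights within $Ch^{-4}$ of the Chebyshev nodes. On each, require $F(y)\in V(y)$ at the $l^a$ points whose $y'$-coordinates are Chebyshev nodes. These are $(m-r)l^d$ linear conditions.

Suppose they hold and $\|F\|=1$. Lemma 9, applied to $Y\wedge F$ on each chosen leaf, gives $\operatorname{dist}(F,V)\le e^{3n-l}$ there. Let $\omega\in\Omega$. At the intersections of $\Gamma_\omega$ with the chosen leaves, (3.7) gives

$$|\tilde MF|/\mathcal N(\omega)\le e^{3n-l}+Ch^de^{-2\delta h^2}\le2e^{3n-l}.$$

Lemma 9, now applied to $\tilde MF/\mathcal N(\omega)$ on $\Gamma_\omega$, proves (4.3).

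*Step 2: a matching lower bound.* Choose a subspace $Z\subset\mathbb C^m$ of dimension $m-r$ such that

$$\operatorname{dist}(z,V(y))\ge e^{-n}|z|\quad\text{for all } z\in Z \tag{4.4}$$

outside a negligible subset of each leaf of $\mathcal H$. A random $Z$ has this property, by Fubini's theorem. We claim that

$$[F]\ge e^{-3t}\Big(\sum|F_\beta|^2\Big)^{1/2}\qquad\text{for } F\in\mathcal P\otimes Z. \tag{4.5}$$

Normalize $\sup_\square|F|=1$. By Markov's inequality, $|F|\ge1/2$ on a horizontal ball of radius $h^{-3}\rho$ in a leaf of $\mathcal H$. We may take this ball to have all its labels in $[-1,1]^a$.

On this ball, $|Y\wedge F|\ge e^{-4n}$ outside a negligible set. Apply $(*)$ to $Y\wedge F$, and use (4.1) and (4.17). We find a clean point where (4.4) holds and $V+\mathbb CF$ has depth less than $t$.

At that point $\|S|_V\|\le e^{-\delta h^2}$, by (3.1), (3.3) and (3.7). Hence

$$e^{-t}\le Ce^n\big(|SF|+e^{-\delta h^2}\big).$$

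Now (4.2) gives $[F]\ge e^{-2t}$. Since $\sum|F_\beta|^2\le C\sup_\square|F|^2$, this proves (4.5).

*Step 3: comparison of determinants.* By John's theorem there is a Hermitian form $\mathfrak q$ with $[F]^2\le\mathfrak q(F)\le h^C[F]^2$. Put

$$\mathsf H(F)=\|F\|^2+e^{2h}\mathfrak q(F),$$

and compute determinants relative to $\|\cdot\|$. Set

$$\Delta=2(m-r)\sum_{|\beta|<h}(h-|\beta|).$$

By (4.3) and the minimax principle, at most $(m-r)l^d$ eigenvalues of $\mathfrak q$ exceed $e^{10n-2l}$. There are exactly $(l+1)^d-l^d$ indices with $|\beta|=l$. Together with (4.5), this gives

$$\log\det\mathsf H\le\Delta+Cnh^d,\qquad \log\det\mathsf H|_{\mathcal P\otimes Z}\ge\Delta-Cth^d. \tag{4.6}$$

Let $e_1,\dots,e_r$ be an orthonormal basis of $Z^\perp$, and put $l=h/t^2$. Restrict $\mathsf H$ to $(\mathcal P\otimes Z)\oplus\mathcal P_le_i$. Restriction does not increase the determinant, because $\mathsf H\ge\|\cdot\|^2$.

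By (4.6), the Schur complement on $\mathcal P_le_i$ has determinant at most $e^{Cth^d}$. This space has dimension $h^d/t^{2d}$, so some eigenvalue is at most $e^{Ct^{2d+1}}$. Thus there are $f_i\in\mathcal P_l$ with $\|f_i\|=1$ and $G_i\in\mathcal P\otimes Z$ such that $\Phi_i=f_ie_i+G_i$ satisfies

$$\|\Phi_i\|^2+e^{2h}[\Phi_i]^2\le e^{Ct^{2d+1}}\le e^{\sqrt h}.$$

This gives (i), and with (4.2) it gives (ii).

Finally, $f_i$ has degree less than $l$ in each variable, and $\sup_\square|f_i|\ge ce^{-l}$. Apply (2.5), after rescaling, with $H=Cl$ and $\theta=e^{-t}$. We get $|f_i|\ge e^{-Ch/t}$ outside a negligible set. Since $|\Xi|\ge\prod|f_i|$, (iii) follows. ∎

Partition the torus into equal cubes of side comparable to $c\rho$, with $c$ small. Apply Lemma 10 at the center $o$ of each cube. On that cube, let $\mathcal V(y)$ be the subspace defined by $\Xi^o(y)$.

Let $\mathcal B$ be the set of points $y$ such that $y$ is within $C\rho_0$ of the boundary of a cube, or the inequality in (iii) fails at $y$ or at $Ty$. This set is negligible.

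**LEMMA 11** *For $y\notin\mathcal B$,*

$$\operatorname{dist}\big(A(y)\mathcal V(y),\mathcal V(Ty)\big)\le e^{-h/3}. \tag{4.7}$$

*Moreover, for every $p$, a point $y$ with law $T^{j_0}_*\nu_p$ satisfies*

$$\mathbb P\{y\notin\mathcal B,\ D(y,\mathcal V(y))<h/2\}\le3\delta. \tag{4.8}$$

**Proof.** Let $o$ and $o'$ be the centers belonging to $y$ and $Ty$. Take a cube $U$ of side $c\rho$ about $y$, such that $U$ and $TU$ lie in the middle halves of the boxes of $o$ and $o'$. Consider

$$X'(z)=\Phi_i^o(z)\wedge\big(\wedge^r\tilde A(z)\big)^{-1}\Xi^{o'}(Tz).$$

This function is holomorphic and bounded by $e^{Ch}$ on a complex ball of radius $\rho$ about $y$. So on $U$ it is within $e^{-h}$ of a polynomial of degree $Ch$.

Suppose $|X'(y)|>e^{-h/2}$. By Markov's inequality, $|X'|\ge e^{-h/2}/4$ on a horizontal ball of radius $h^{-3}\rho$ in $U$. By (4.1) and (4.17), on a proportion at least $1-C\delta$ of this ball, $z$ is clean for $o$ and $Tz$ is clean for $o'$.

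At such points, the $r+1$ vectors whose product is $X'$ have norms at most $Ce^{\sqrt h}$. Their images under $S(z)$ have norms at most $Ce^{2\sqrt h-h}$. By Cramer's rule, their span has depth at least $h/3>t$. This contradicts $(*)$.

Hence $|X'(y)|\le e^{-h/2}$ for every $i$. Together with Lemma 10(i) and (iii), this gives (4.7).

For (4.8), note that a point $y\notin\mathcal B$ that is clean for its center has $D(y,\mathcal V(y))\ge h/2$, again by Cramer's rule. By Lemma 4(i) and (4.1), $y$ is typical with probability at least $1-2\delta$, up to a negligible error.

Suppose the label of $y$ is outside the set $\Omega$ of its center. Then the point coupled with $y$ in Lemma 4(ii) has the same label in the same box. By (4.17), the union over all boxes of the points with such labels has Lebesgue measure at most $Ch^{-10d}$. This proves (4.8). ∎

## 5 Proof of Theorem 1.

If $r=0$, put $\mathcal V=\{0\}$ and $\mathcal B=\emptyset$. Put $\kappa=g/100$.

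Start the chain at a Lebesgue distributed point. By Lemma 4(i), the law of $x$ is then $\approx$ Lebesgue measure. Let $\mathcal Q$ be the event that $T^ix\in\mathcal B$ for some $i\le2N$. It is negligible. So, outside a negligible event,

$$\mathbb P(\mathcal Q\mid\mathcal F_i)\le\delta\quad\text{for all } i. \tag{5.1}$$

Since $r<m$, Fubini's theorem gives a fixed unit vector $v$ with $\operatorname{dist}(v,\mathcal V(x))\ge e^{-n}$ outside a negligible event. Put

$$v_j=M_j(x)v,\qquad \theta_j=\operatorname{dist}\big(v_j/|v_j|,\ \mathcal V(T^jx)\big).$$

We show that, outside a negligible event, for all multiples $j<N$ of $k$,

$$\theta_j\ge e^{-3\kappa k},\qquad |v_{j+k}|\ge e^{(\lambda-4\kappa)k}|v_j|. \tag{5.2}$$

Fix such a $j$, and let $o$ be the center belonging to $p_j$. Define fields at $p_j$ by

$$X=\Xi^o|_{\mathbb D_{p_j}},\qquad X'=X\wedge\big((M_jv)\circ T^{-j}\big).$$

If $r=0$, take $X=1$. The event that both fields are tame belongs to $\mathcal F_j$. It occurs whenever $\mathcal Q$ fails and $\theta_j\ge e^{-3\kappa k}$. On this event, restart the chain, and denote the subspaces at time $i\ge j$ by $V_i\subset V_i'$.

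Outside $\mathcal Q$, we have $V_j(T^jx)=\mathcal V(T^jx)$. By (4.7), $V_i$ stays within $e^{Ck-h/3}\le e^{-h/4}$ of $\mathcal V$ along the orbit, for $2k$ steps.

Let $i\in[j,j+k)$ be a multiple of $\ell$. By (4.8), (5.1), (3.4) and (2.4), $V_i$ has depth at least $h/5$ on a set of $\nu_{p_i}$-measure at least $1-5\delta$. By Lemma 6(i), we may assume that $X_i'$ is tame. Then (3.5) and Lemma 7 give a set of $\nu_{p_i}$-measure at least $1-2\epsilon$ on which

$$D(y,V_i)\ge h/5,\qquad D(y,V_i')<t,\qquad y\text{ is }\ell\text{-good}.$$

Let $\gamma(y)$ be the factor by which $M_\ell(y)$ expands the line $V_i'/V_i$. Split $M_\ell(y)w$, for $w\in V_i'$, into a part in $M_\ell(y)V_i$ and an orthogonal part. This gives

$$\|M_K(y)|_{V_i'}\|\le\gamma(y)\|M_{K-\ell}(T^\ell y)\|+e^{C\ell}\|M_K(y)|_{V_i}\|.$$

On the set above, (3.2) therefore gives $\gamma\ge e^{(\lambda-3\delta)\ell}$, and (3.3) gives $\|M_\ell|_{V_i}\|\le2e^{-g\ell/2}\|M_\ell\|$. Everywhere, $\gamma\ge B^{-\ell}$. Consequently

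$$\int\log\gamma\,d\nu_{p_i}\ge(\lambda-C\epsilon)\ell,\qquad \int\log\|M_\ell|_{V_i}\|\,d\nu_{p_i}\le(\lambda-g/3)\ell.$$

The second inequality is not needed if $r=0$.

The factor $\gamma$ is a quotient of two volume expansions, so (2.7) applies to both quantities. Let $P=M_k(T^jx)$, and let $\Gamma$ be its expansion on $V_j'/V_j$. If $\epsilon$ is small, then (2.7) and (2.8) give, outside a negligible event,

$$\begin{gathered}\Gamma\ge e^{(\lambda-\kappa)k},\qquad \|P|_{V_j}\|\le e^{(\lambda-g/4)k},\\ \|P\|\le e^{(\lambda+\kappa)k},\qquad \|\wedge^2P\|\le e^{(2\lambda-g+\kappa)k}.\end{gathered} \tag{5.3}$$

Suppose $\theta_j\ge e^{-3\kappa k}$, and let $w=v_j/|v_j|$. Then

$$\operatorname{dist}(Pw,PV_j)=\theta_j\Gamma,\qquad |Pw|\le\|P|_{V_j}\|+\theta_j\|P\|\le2\theta_je^{(\lambda+\kappa)k}.$$

It follows that $|Pw|\ge e^{(\lambda-4\kappa)k}$ and

$$\theta_{j+k}\ge\tfrac12e^{-2\kappa k}-e^{-h/4}\ge e^{-3\kappa k}.$$

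This proves (5.2) by induction.

We next show that $v$ realizes the norm of every long block. Use orthonormal bases whose first vectors are $v_j/|v_j|$. The consecutive blocks $M_k(T^jx)$ then take the form

$$\begin{pmatrix}w_j&b_j\\0&D_j\end{pmatrix},\qquad w_j=|v_{j+k}|/|v_j|.$$

By (5.2) and (5.3), $\|b_j\|\le e^{5\kappa k}w_j$. Also, $w_j\|D_j\|$ is at most the norm of the second exterior power of the block, so $\|D_j\|\le w_j/2$. Multiplying the blocks and summing a geometric series, we obtain, for multiples $j<j'\le N$ of $k$,

$$\|M_{j'-j}(T^jx)\|\le e^{gk}\,|v_{j'}|/|v_j|. \tag{5.4}$$

Apply (5.4) to consecutive intervals of length $n^R$, and integrate. Since $k\le n^{R-3}$,

$$L_N\ge L_{n^R}-n^{-2}.$$

For $j\le n^{R^2}=N/n$, subadditivity gives $L_N\le L_j+C/n$. We have proved the following.

**PROPOSITION 9+3** *(Proposition 12) Let $T$ satisfy (H1)–(H3), let $A$ satisfy (2.2) with $m\ge2$, and let $g>0$. There are $\eta>0$, $R\ge2$ and $n_*$, depending only on $m$, $g$ and the constants in those hypotheses, with the following property. If (2.3) holds for a square $n\ge n_*$, then*

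$$L_j\ge L_{n^R}-n^{-1/2}\qquad\text{for all } j\le n^{R^2}. \tag{5.5}$$

To complete the proof of Theorem 1, let $(T_\iota,A_\iota)\to(T,A)$ as in its statement. The hypotheses (H1)–(H3) and (2.2) hold uniformly for large $\iota$. Each $L_j$ converges along the sequence, so

$$\limsup L(T_\iota,A_\iota)\le L(T,A). \tag{5.6}$$

Assume first that $\lambda_1(T,A)-\lambda_2(T,A)=3g>0$. Fix a large square $n$. For all large $\iota$, the pair $(T_\iota,A_\iota)$ satisfies

$$\Lambda_n\le2L_n-2g,\qquad L_j\ge L_n-\eta\quad(j\le n^R).$$

Put $n_i=n^{R^i}$. We apply Proposition 12 to this pair successively at $n_0,n_1,n_2,\dots$

The second condition of (2.3) at $n_{i+1}$ follows from (5.5) at $n_i$. The first persists because $\Lambda_{n_i}\le\Lambda_n$, while

$$L_{n_i}\ge L_n-\eta-2n^{-1/2}\ge L_n-g/2.$$

Summing the errors in (5.5), we get

$$L(T_\iota,A_\iota)\ge L_{n^R}(T_\iota,A_\iota)-2n^{-1/2}.$$

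Hence $\liminf L(T_\iota,A_\iota)\ge L(T,A)-2n^{-1/2}$. Let $n\to\infty$. Together with (5.6), this proves continuity of $L$ at $(T,A)$.

In general, put $\Sigma_i=\lambda_1+\dots+\lambda_i$. The sums $\Sigma_0=0$ and $\Sigma_m=\int\log|\det A|$ are continuous. If $\lambda_i(T,A)>\lambda_{i+1}(T,A)$, then $\wedge^iA$ has a simple top exponent. So $\Sigma_i$ is continuous at $(T,A)$, by the case just treated.

Any other index $i$ lies between two consecutive indices $i_1<i_2$ of these kinds. The function $i\mapsto\Sigma_i(T,A)$ is affine on $[i_1,i_2]$, while $i\mapsto\Sigma_i(T_\iota,A_\iota)$ is concave. Convergence at the endpoints therefore gives

$$\liminf\Sigma_i(T_\iota,A_\iota)\ge\Sigma_i(T,A).$$

The opposite inequality is (5.6) for $\wedge^iA$. Thus every $\Sigma_i$, and hence every $\lambda_i$, is continuous. ∎

## References

[1] A. Avila, D. Damanik, Z. Zhang, Schrödinger operators with potentials generated by hyperbolic transformations: I, Invent. Math. 231 (2023).

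[2] A. Avila, A. Eskin, M. Viana, Continuity of the Lyapunov exponents of random matrix products, arXiv:2305.06009.

[3] A. Avila, S. Jitomirskaya, C. Sadel, Complex one-frequency cocycles, J. Eur. Math. Soc. 16 (2014).

[4] L. Backes, A. Brown, C. Butler, Continuity of Lyapunov exponents for cocycles with invariant holonomies, J. Mod. Dyn. 12 (2018).

[5] J. Bochi, Genericity of zero Lyapunov exponents, Ergodic Theory Dynam. Systems 22 (2002).

[6] C. Bocker-Neto, M. Viana, Continuity of Lyapunov exponents for random two-dimensional matrices, Ergodic Theory Dynam. Systems 37 (2017).

[7] J. Bourgain, Positivity and continuity of the Lyapounov exponent for shifts on $\mathbb T^d$ with arbitrary frequency vector and real analytic potential, J. Anal. Math. 96 (2005).

[8] J. Bourgain, S. Jitomirskaya, Continuity of the Lyapunov exponent for quasiperiodic operators with analytic potential, J. Stat. Phys. 108 (2002).

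[9] J. Bourgain, W. Schlag, Anderson localization for Schrödinger operators on $\mathbb Z$ with strongly mixing potentials, Comm. Math. Phys. 215 (2000).

[10] R. Bowen, *Equilibrium states and the ergodic theory of Anosov diffeomorphisms*, Lecture Notes in Math. 470, Springer, 1975.

[11] D. Burguet, G. Liao, Y. Tong, Entropic continuity of Lyapunov exponents in arbitrary dimension, arXiv:2611.34165.

[12] C. Butler, Discontinuity of Lyapunov exponents near fiber bunched cocycles, Ergodic Theory Dynam. Systems 38 (2018).

[13] R. de la Llave, Analytic regularity of solutions of Livsic's cohomology equation and some applications to analytic conjugacy of hyperbolic dynamical systems, Ergodic Theory Dynam. Systems 17 (1997).

[14] D. Dolgopyat, Limit theorems for partially hyperbolic systems, Trans. Amer. Math. Soc. 356 (2004).

[15] P. Duarte, S. Klein, *Lyapunov exponents of linear cocycles: continuity via large deviations*, Atlantis Press, 2016.

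[16] P. Duarte, S. Klein, M. Poletti, Hölder continuity of the Lyapunov exponents of linear cocycles over hyperbolic maps, Math. Z. 302 (2022).

[17] H. Furstenberg, Y. Kifer, Random matrix products and measures on projective spaces, Israel J. Math. 46 (1983).

[18] L. Ge, Y. Wang, J. You, X. Zhao, Transition space for the continuity of the Lyapunov exponent of quasiperiodic Schrödinger cocycles, arXiv:2102.05175.

[19] M. Goldstein, W. Schlag, Hölder continuity of the integrated density of states for quasi-periodic Schrödinger equations and averages of shifts of subharmonic functions, Ann. of Math. 154 (2001).

[20] S. Gouëzel, C. Liverani, Banach spaces adapted to Anosov systems, Ergodic Theory Dynam. Systems 26 (2006).

[21] M. Jarnicki, P. Pflug, *Separately analytic functions*, European Mathematical Society, 2011.

[22] J.-L. Journé, A regularity lemma for functions of several variables, Rev. Mat. Iberoamericana 4 (1988).

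[23] Y. Katznelson, Ergodic automorphisms of $\mathbb T^n$ are Bernoulli shifts, Israel J. Math. 10 (1971).

[24] R. Mañé, *Ergodic theory and differentiable dynamics*, Springer, 1987.

[26] Y. Wang, J. You, Examples of discontinuity of Lyapunov exponent in smooth quasiperiodic cocycles, Duke Math. J. 162 (2013).

[27] J. Xu, S. Zhang, Energy discontinuity of the Lyapunov exponent for quasiperiodic Schrödinger operators with Gevrey potentials, arXiv:2610.32623.
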